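\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theor}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{On non-subanalyticity of small sub-Riemannian spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1997 Agrachev, Bonnard, Chyba and Kupka found that the spheres of the flat Martinet structure are not subanalytic. We prove the same for the small spheres of every real analytic sub-Riemannian structure on a rank $2$ distribution $D$, centered at any point where $D^3\neq D^2$. In dimension at least $4$ this covers all centers outside a proper analytic subset. The theorem extends to any rank in the presence of an abnormal extremal satisfying the Goh and strong Legendre conditions. We lift the problem to the cotangent bundle, follow a family of minimizers that approaches an abnormal extremal, and continue this family to complex values of its parameter, where it oscillates. We also exhibit Carnot groups, one of rank $2$ and one of step $3$, whose spheres are not definable in any o-minimal structure.
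\end{abstract}
\maketitle

\section{Introduction}

A sub-Riemannian structure on an $n$-dimensional manifold $M$ is a bracket generating distribution $D$ with a Euclidean norm on its fibers. Throughout the paper $M$, $D$ and the norm are real analytic. The distance between two points is the infimum of the lengths of the curves tangent to $D$ that join them. Denote by $B_T$ and $S_T$ the closed ball and the sphere of radius $T$ about a fixed point $q_0$. Unless $D=TM$, even small spheres are singular. The classical question is \emph{whether small spheres are subanalytic}, which would give them a finite analytic stratification and \L ojasiewicz inequalities.

The answer is positive when there are no nonconstant abnormal minimizers \cite{Ag,Ja}, for instance in the contact case. It is also positive for $2$-generating and medium fat distributions \cite{AS99}. Agrachev and Gauthier \cite{AG} proved it for generic germs of every rank at least $3$. They also showed that in high dimensions the distance from $q_0$ is not subanalytic at $q_0$ itself, but this does not concern individual spheres.

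Rank $2$ is different, because here abnormal minimizers cannot be removed by a perturbation \cite{LS,AS95}. The spheres of the flat Martinet structure on $\R^3$ are not subanalytic \cite{ABCK}. The same follows for the Carnot groups that project onto this structure; for the Engel group see \cite{Sa}. Bonnard, Chyba, Launay and Tr\'elat studied deformations of the Martinet metric \cite{BC,BLT,BT}, and Tr\'elat \cite{Tr} proved non-subanalyticity for a three-parameter family of them. These results rest on a detailed analysis of a pendulum equation. In integrable cases this analysis also places the sphere, near the abnormal direction, in the log-exp category.

This work left two questions, which to our knowledge have remained open: \textbf{are small spheres non-subanalytic for a general rank $2$ structure with abnormal extremals, and do sub-Riemannian spheres always belong to some larger tame category, such as the log-exp one?}

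We answer both. By Theorem \ref{main} and Corollary \ref{rank2}, if $D$ has rank $2$ and $D^3(q_0)\ne D^2(q_0)$, then \emph{no} sufficiently small sphere about $q_0$ is subanalytic, whatever the metric. This includes every Martinet structure and, for $n\geq4$, every rank $2$ structure outside a proper analytic subset. Together with \cite{Ag,AG} it completes the generic picture: a generic germ has subanalytic small spheres if and only if its rank is at least $3$ or $n\le3$. By Theorem \ref{wild}, there are Carnot groups whose spheres are definable in no o-minimal structure at all.

Our setting resembles the symplectification of Doubrov and Zelenko \cite{DZ}, whose characteristic curves supply our abnormal extremals in rank $2$. They pass from $D$ to the annihilator $(D^2)^\perp\subset T^*M$, which is foliated by abnormal extremals, and obtain invariants by transporting the fibers of $T^*M$ along these curves. We transport the fiber over $q_0$ by the geodesic flow close to $(D^2)^\perp$, keep the time fixed, and vary the distance to $(D^2)^\perp$. The motion transversal to $(D^2)^\perp$ is hyperbolic with a large rate $k$, as in the pendulum reduction of \cite{BT}. It leaves on the sphere a trace of the form $\tanh k\varphi$, where $\varphi$ is a positive constant.

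For real $k$ the significant part of this trace is exponentially small, and for a general metric it is hidden by all the terms of an asymptotic series. We therefore continue the minimizers to a half-plane of complex $k$. Along its boundary $\tanh k\varphi$ oscillates with an amplitude of order one, and a first approximation is enough to contradict subanalyticity.

\section{Abnormal extremals}

Let $D$ have rank $m+1\geq 2$. Put $D^1=D$ and $D^{j+1}=D^j+[D,D^j]$, and let $(D^j)^\perp\subset T^*M$ be the annihilator of $D^j$. A vector field $X$ defines the function $h_X(\lambda)=\lambda\cdot X$ on $T^*M$. Its Hamiltonian field $\vec h_X$ projects to $X$ and satisfies $\vec h_X h_Y=h_{[X,Y]}$.

\begin{defin}
Let $X_0$ be an analytic unit section of $D$, let $\lambda(t)$ be an integral curve of $\vec h_{X_0}$ defined near $t=0$, and let $\gamma(t)$ be its projection to $M$. We call $\lambda$ a \emph{Goh--Legendre extremal} if $\lambda(t)\in(D^2)^\perp$ and the quadratic form
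$$Q_t(Y)=\lambda(t)\cdot\bigl[Y,[Y,X_0]\bigr]$$
is definite on the orthogonal complement of $X_0$ in $D(\gamma(t))$.
\end{defin}

Since $\lambda(t)$ annihilates $D^2$, the number $Q_t(Y)$ depends only on the value of the section $Y$ at $\gamma(t)$. Replacing $\lambda$ by $-\lambda$, we may assume that $Q_t$ is positive. In rank $2$ such extremals are supplied by the characteristic curves of \cite[Section 2]{DZ}.

\begin{lemma}\label{char}
If $D$ has rank $2$, then a Goh--Legendre extremal passes through every point of $(D^2)^\perp\setminus(D^3)^\perp$.
\end{lemma}

{\bf Proof.} Take an orthonormal frame $Y_1,Y_2$ of $D$. Put $Y_3=[Y_1,Y_2]$, $Y_4=[Y_1,Y_3]$, $Y_5=[Y_2,Y_3]$ and $H_i=h_{Y_i}$. Near the given point the field
$$(H_4^2+H_5^2)^{-1/2}\,(H_4\vec H_2-H_5\vec H_1)$$
is analytic. It annihilates $H_3$, and it takes $H_1$ and $H_2$ to multiples of $H_3$. Hence its integral curve $\lambda$ through this point stays in $(D^2)^\perp$.

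The projection $\gamma$ is tangent to $D$ and has unit speed. Choose an analytic orthonormal frame $X_0,X_1$ with $\dot\gamma=X_0$. As $H_1=H_2=0$ on $\lambda$, this curve is an integral curve of $\vec h_{X_0}$. Differentiating the identity $\lambda\cdot[X_0,X_1]=0$ gives $\lambda\cdot[X_0,[X_0,X_1]]=0$. Since $\lambda\notin(D^3)^\perp$, it follows that $Q_t(X_1)\neq0$. $\Box$

\medskip
From now on $\lambda$ is a Goh--Legendre extremal with $\gamma(0)=q_0$, and the rank is arbitrary. We need coordinates of the kind used in \cite{LS}. In the next lemma $O(\cdot)$ denotes an element of the corresponding ideal of analytic functions. The formulas may therefore be differentiated and used for complex values of the coordinates.

\begin{lemma}\label{coord}
Near $q_0$ there are an analytic orthonormal frame $X_0,\dots,X_m$ of $D$, analytic coordinates $(x,y,w)\in\R\times\R^m\times\R^{n-m-1}$, an analytic function $z$, and positive analytic functions $\omega_1(x),\dots,\omega_m(x)$ with the following properties. We have $\gamma(t)=(t,0,0)$ and $z(\gamma(t))=0$. With $\xi=(y,w)$ and $1\le j\le m$,
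\begin{align}
X_0&=\p_x+O(|\xi|), & X_j&=\p_{y_j}+O(|y|),\label{frame}\\
X_0z&=\tfrac12\sum_i\omega_i(x)^2y_i^2+O(|w||\xi|+|y|^3), & X_jz&=O(|y||\xi|).\label{zform}
\end{align}
\end{lemma}

{\bf Proof.} By Rellich's theorem \cite[Ch.~II, \S6]{Ka}, the forms $Q_t$ have an orthonormal eigenbasis that is analytic in $t$. Denote the eigenvalues by $\omega_j(t)^2$, and extend the eigenvectors to analytic fields $X_1,\dots,X_m$ completing $X_0$ to an orthonormal frame.

Take an analytic submanifold of dimension $n-m$ that contains $\gamma$ and is transversal to $X_1,\dots,X_m$. Choose coordinates $(x,w)$ on it with $\gamma(t)=(t,0)$. Give the coordinates $(x,y,w)$ to the image of $(x,w)$ under the time one flow of $\sum y_jX_j$. Then \eqref{frame} holds, and $\sum y_jX_j=\sum y_j\p_{y_j}$. Let $z=\sum_l(\lambda(x)\cdot\p_{w_l})w_l$. Then $z=0$ and $dz=\lambda$ along $\gamma$.

The function $X_jz$ vanishes for $y=0$, so $X_jz=\sum_ic_{ij}(x)y_i+O(|y||\xi|)$, where $c_{ij}=X_iX_jz|_\gamma$. The matrix $(c_{ij})$ is skew-symmetric because $\sum y_jX_jz=0$. It is symmetric because $\lambda$ annihilates $[X_i,X_j]$. Hence it is zero.

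The flow of $X_0$ transports $\lambda$ to itself, so $X_0z$ and $d(X_0z)=L_{X_0}dz$ vanish along $\gamma$. Finally,
$$[X_i,[X_j,X_0]]z=X_iX_jX_0z-X_iX_0X_jz-X_jX_0X_iz+X_0X_jX_iz.$$
The last three terms vanish on $\gamma$, since $X_iz$ and $X_jz$ are $O(|\xi|^2)$ and $X_0$ is tangent to $\gamma$. So the Hessian of $X_0z$ in $y$ at $\gamma(t)$ is $Q_t$. $\Box$

\section{The extremal problem associated with an abnormal extremal}

In this section $T>0$ is sufficiently small. The constants $c,C>0$ and those implied by $O(\cdot)$ do not depend on $T$, on the control, or on the parameters $\e,\beta$ introduced below. We fix bounds $0<\omega_-\le\omega_j\le\omega_+$ and write $\Omega=\operatorname{diag}(\omega_1,\dots,\omega_m)$. The symbol $\|\cdot\|$ denotes the supremum norm on $[0,T]$.

The ball $B_T$ is compact. It consists of the endpoints $q(T)$ of the trajectories
$$\dot q=\sum_{i=0}^m u_iX_i(q),\qquad q(0)=q_0,\qquad |u|\le1.$$
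Write $\bar u=(u_1,\dots,u_m)$ and attach to a trajectory the numbers
$$E=\int_0^T(1-u_0)\,dt,\qquad I=\int_0^T|y|^2dt.$$
Clearly $0\le E\le2T$, $\int|\bar u|^2\le 2E$ and $\|\xi\|\le CT$. The following estimates are a version of those behind the local optimality theorems of \cite{LS,AS95}.

\begin{lemma}\label{coerc}
Every trajectory satisfies
\begin{gather}
\|w\|+\int_0^T|\xi|\,dt\le C\sqrt{TI},\qquad \|y\|^2\le C(\sqrt{IE}+I),\label{sup}\\
\Bigl|x(t)-t+\int_0^t(1-u_0)\,ds\Bigr|\le C\sqrt I,\label{xest}\\
z(q(T))\ge cI-CE^3.\label{zest}
\end{gather}
Moreover, $\gamma(T)\in S_T$.
\end{lemma}

{\bf Proof.} By \eqref{frame},
$$\dot x=u_0+O(|\xi|),\qquad \dot y=\bar u+O(|\xi|),\qquad \dot w=O(|\xi|).$$
Gronwall's inequality gives the first part of \eqref{sup}, and then \eqref{xest}. The $L^2$-norm of $\dot y$ is at most $C(\sqrt E+\sqrt I)$. So the second part of \eqref{sup} follows from $\|y\|^2\le2\int|y||\dot y|$.

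Now write
$$z(q(T))=\int X_0z-\int(1-u_0)X_0z+\sum_{j\geq1}\int u_jX_jz.$$
By \eqref{zform} and \eqref{sup} the first term is at least $(\frac12\omega_-^2-CT)I$. In absolute value, the second term is at most $CE\|\xi\|^2\le C(E^{3/2}I^{1/2}+EI)$, and the third is at most $C\sqrt{EI}\,\|\xi\|\le C\bigl((IE)^{3/4}+\sqrt E\,I\bigr)$. By Young's inequality both $E^{3/2}I^{1/2}$ and $(IE)^{3/4}$ are at most $\delta I+C_\delta E^3$ for any $\delta>0$. Since $E\le 2T$ is small, \eqref{zest} follows.

If $q(T)=\gamma(T)$, then $E\le C\sqrt I$ by \eqref{xest}, and \eqref{zest} gives $cI\le CE^3\le CTI$. Hence $I=E=0$, so the trajectory has length $T$. Thus $\gamma(T)\in S_T$. $\Box$

\medskip
The next lemma will be used twice, first for real and then for complex $k$.

\begin{lemma}\label{linear}
Let $\omega$ be one of the functions $\omega_j$, let $\varphi=\int_0^T\omega\,dt$, and let $\re k\ge1/T$. For $a,b\in\mathbb C$ and continuous $g^\pm$ the problem
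$$\dot\alpha^\pm=\pm k\omega\alpha^\pm+g^\pm,\qquad \alpha^+(0)+\alpha^-(0)=2a,\qquad\alpha^+(T)-\alpha^-(T)=2b$$
has a unique solution. It depends holomorphically on $k$, and
\begin{equation}\label{green}
\|\alpha^\pm\|\le C\Bigl(|a|+|b|+\frac{\|g^+\|+\|g^-\|}{\re k}\Bigr).
\end{equation}
If $g^\pm=0$, then
\begin{equation}\label{tanh}
\tfrac12\bigl(\alpha^+(T)+\alpha^-(T)\bigr)=b\tanh k\varphi+\frac{a}{\cosh k\varphi}.
\end{equation}
\end{lemma}

{\bf Proof.} Integrate the equation for $\alpha^+$ backward from $T$ and the equation for $\alpha^-$ forward from $0$. The kernels are bounded by $\exp(-\omega_-|t-s|\re k)$. The boundary conditions become
$$e^{-k\varphi}\alpha^+(T)+\alpha^-(0)=2a+\rho_1,\qquad \alpha^+(T)-e^{-k\varphi}\alpha^-(0)=2b+\rho_2,$$
where $|\rho_i|\le C(\|g^+\|+\|g^-\|)/\re k$. The determinant of this system is $-(1+e^{-2k\varphi})$, and $|e^{-2k\varphi}|\le e^{-2\omega_-}<1$. Solving the system gives all the assertions. $\Box$

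\medskip
For small $\e>0$ and $\beta\in\R^m$ with $|\beta|\le1$ consider the problem
\begin{equation}\label{prob}
f=z-\e^2x-\e^3\beta\cdot y\ \longrightarrow\ \min\quad\text{on}\quad B_T\cap\{x\ge T-\e^{3/2}\}.
\end{equation}
It has a solution, because the set is compact and contains $\gamma(T)$. The restriction on $x$ excludes trajectories that decrease $z$ by making a loop.

We measure a covector $p$ from the graph of $-dz$, putting $r=p+dz=(r_x,r_y,r_w)$. This change of variables is symplectic, and $h_{X_i}$ becomes
$$h_i=r\cdot X_i-X_iz.$$
With $\rho=|r|+|\xi|$, Lemma \ref{coord} gives
\begin{equation}\label{hest}
\begin{gathered}
h_0=r_x+O(\rho|\xi|),\qquad h_j=r_{y_j}+O(\rho|\xi|)\quad(j\geq1),\\
\p_qh_i=O(\rho),\qquad \p_xh_i=O(\rho|\xi|)\quad(i\ge0),\\
-\p_yh_0=\Omega(x)^2y+O(|r|+|w|+|y|^2).
\end{gathered}
\end{equation}
The relevant boundary value problem is
\begin{gather}
\dot q=\sum_i u_iX_i,\qquad \dot r=-\sum_i u_i\,\p_qh_i,\qquad u_i=\frac{h_i}{(h_0^2+\dots+h_m^2)^{1/2}},\label{ham}\\
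q(0)=q_0,\qquad r(T)=\e^2dx+\e^3\beta\cdot dy.\label{bc}
\end{gather}
Put $k=1/\e$ and introduce the rescaled variables $Z=(V,Y,W,U,\Theta,P)$ by
\begin{equation}\label{scale}
\begin{aligned}
x&=t+\e^2V,&y&=\e^2Y,&w&=\e^2W,\\
r_x&=\e^2+\e^3U,&r_y&=\e^3\Theta,&r_w&=\e^2P.
\end{aligned}
\end{equation}

\begin{prop}\label{apriori}
There is a constant $K_0$, independent of $T$, with the following property. If $\e$ is small enough, depending on $T$, then every solution of \eqref{prob} lies on $S_T$ and is the endpoint of a solution of \eqref{ham}, \eqref{bc} with $h_0>0$ and $\|Z\|\le K_0$.
\end{prop}

{\bf Proof.} Take a trajectory that ends at a solution of \eqref{prob}.

{\bf 1)} \emph{Integral bounds.} The restriction on $x$ and \eqref{xest} give $E\le\e^{3/2}+C\sqrt I$, so $E^3\le2\e^3E+CTI$. Then \eqref{zest} gives $z(q(T))\ge\frac c2I-C\e^3E$. Insert this, together with \eqref{sup} and \eqref{xest}, in the inequality $f(q(T))\le f(\gamma(T))$. We get
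$$\tfrac c2I+(\e^2-C\e^3)E\le C\e^2\sqrt I+C\e^3(IE)^{1/4}.$$
So the number $N=\e^{-4}I+\e^{-2}E$ satisfies $N\le C\sqrt N$, and $N\le C$. By Lemma \ref{coerc},
\begin{equation}\label{first}
\|x-t\|+\|w\|+\int|\xi|\le C\e^2,\qquad \int|\xi|^2\le C\e^4,\qquad\|y\|\le C\e^{3/2}.
\end{equation}
In particular the restriction on $x$ is not active.

{\bf 2)} \emph{The covector.} Apply the Pontryagin maximum principle with free right endpoint \cite{AgSa}. It gives a covector with $p(T)=-df$, which is \eqref{bc}, satisfying the second equation of \eqref{ham}. The control maximizes $\sum u_ih_i$, and the maximal value $H=(\sum h_i^2)^{1/2}$ is constant.

By \eqref{hest} we have $|\dot r|\le C(|r|+|\xi|)$, so $\|r\|\le C\e^2$. Then $\dot r_x=O(\rho|\xi|)$ and \eqref{first} give $\|r_x-\e^2\|\le C\e^4$. Since $\rho|\xi|\le C\e^3$, we obtain
$$h_0=\e^2+O(\e^3),\qquad h_j=r_{y_j}+O(\e^3).$$
Evaluation at $t=T$ shows that $H=\e^2+O(\e^3)>0$. Hence $u_i=h_i/H$, as required in \eqref{ham}. It follows that $u_0=1+O(\e)$ and $\bar u=O(\e^{1/2})$. Also $df\neq0$ at $q(T)$. So $q(T)$ is not an interior point of $B_T$, and it lies on $S_T$.

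{\bf 3)} \emph{Uniform bounds.} The variables $V,W,U,P$ have already been bounded. From \eqref{hest}, \eqref{first} and the previous step,
$$\dot y=r_y/H+O(\e),\qquad \dot r_y=\Omega(t)^2y+O(\e^2).$$
In the rescaled variables this reads
$$\dot Y=k\Theta+O(k+|\Theta|),\qquad\dot\Theta=k\Omega^2Y+O(k),\qquad Y(0)=0,\quad\Theta(T)=\beta.$$
The components of $\alpha^\pm=\Omega Y\pm\Theta$ therefore solve the problem of Lemma \ref{linear} with $a=0$, $b=\beta_j$ and $\|g^\pm\|\le C(k+A)$, where $A=\|\alpha^+\|+\|\alpha^-\|$. For $k\ge1/T$ estimate \eqref{green} gives $A\le C(1+A/k)$. Hence $A\le C$ for large $k$. $\Box$

\section{The continuation to complex values of the parameter}

Now let $\e$ and $Z$ be complex, while $t$ remains real. In \eqref{ham} we take the branch of the square root that is close to $h_0$.

\begin{lemma}\label{normal}
There is a function $\ell(t,W,P)$ with values in $\mathbb C^m$, analytic in $t$ and affine in $(W,P)$, such that the substitution
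$$\alpha^\pm=\Omega(t)\bigl(Y+\ell(t,W,P)\bigr)\pm\Theta$$
transforms \eqref{ham} into
\begin{equation}\label{sys}
\frac{d}{dt}(V,W,U,P)=R^0,\qquad\dot\alpha^\pm=\pm k\Omega(t)\alpha^\pm+R^\pm.
\end{equation}
For every $K$ there is $\e_K>0$ such that $R=(R^0,R^+,R^-)$ is continuous in $t$, holomorphic in $(Z,\e)$, and bounded for small $t$, $|Z|<2K$ and $0<|\e|<\e_K$.
\end{lemma}

{\bf Proof.} In this proof the constants may depend on $K$. By \eqref{scale} we have $\rho=O(\e^2)$. So \eqref{hest} gives $h_0=\e^2(1+O(\e))$ and $h_j=\e^3\Theta_j+O(\e^4)$. Hence the controls are holomorphic, and
$$u_0=1+O(\e^2),\qquad\bar u=\e\Theta+O(\e^2).$$
By \eqref{frame} and \eqref{hest},
\begin{gather*}
\dot x=1+O(\e^2),\qquad\dot w=O(\e^2),\qquad\dot r_x=O(\e^4),\qquad\dot r_w=O(\e^2),\\
\dot y=\e\Theta+O(\e^2),\qquad\dot r_y=-\p_yh_0+O(\e^3).
\end{gather*}
The first line says that $R^0$ is bounded.

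The function $-\p_yh_0$ vanishes for $(\xi,r)=0$. Its linear part in $(\xi,r)$ is the sum of $\Omega(x)^2y$ and a linear function of $(w,r)$. After the substitution \eqref{scale} it therefore equals $\e^2\Omega(t)^2(Y+\ell)+O(\e^3)$, with $\ell$ as in the statement. Since $\dot W$ and $\dot P$ are bounded, we get
$$\frac d{dt}(Y+\ell)=k\Theta+O(1),\qquad\dot\Theta=k\Omega^2(Y+\ell)+O(1),$$
which gives \eqref{sys}. $\Box$

\begin{remark}
For $m=1$ the manifold $(D^2)^\perp$ is given by the vanishing of $h_0$, $h_1$ and $h_{[X_0,X_1]}$. To leading order these functions are $\e^2$, $\e^3\Theta$ and $\e^2\omega_1^2(Y+\ell)$. Thus the fast variables $\alpha^\pm$ describe the motion transversal to $(D^2)^\perp$.
\end{remark}

\begin{prop}\label{holom}
There are constants $K\ge K_0$ and $C$ such that the following holds for all sufficiently small $T$. For $\re k>1/T$ and $|\beta|\le1$ the problem \eqref{ham}, \eqref{bc} has exactly one solution with $\|Z\|\le K$, and this solution is holomorphic in $k$. Let $\Delta(k)$ be the difference between the values of $Y_1(T)$ for $\beta=(1,0,\dots,0)$ and for $\beta=0$. Then
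\begin{equation}\label{delta}
\Bigl|\Delta(k)-\frac{\tanh k\varphi}{\omega_1(T)}\Bigr|\le CT,\qquad\varphi=\int_0^T\omega_1\,dt.
\end{equation}
\end{prop}

{\bf Proof.} Conditions \eqref{bc} take the form
\begin{gather*}
V(0)=W(0)=0,\qquad U(T)=P(T)=0,\\
\alpha^+(0)+\alpha^-(0)=2\Omega(0)\,\ell(0,0,P(0)),\qquad\alpha^+(T)-\alpha^-(T)=2\beta.
\end{gather*}
Replace $R$ in \eqref{sys} by a given continuous function $g(t)$. The resulting linear problem has a unique solution: one finds $V,W,U,P$ by integration, and then $\alpha^\pm$ from Lemma \ref{linear}. Write this solution as $Z^0+Gg$, where $G$ is a linear operator. Both $Z^0$ and $G$ are holomorphic in $k$. Since $1/\re k<T$, estimate \eqref{green} gives
$$\|Z^0\|\le C_0,\qquad\|Gg\|\le C_0T\|g\|,$$
with $C_0$ independent of $T,k,\beta$.

Put $K=\max(K_0,2C_0)$ and take $T<\e_K$, so that $|\e|<\e_K$. By Lemma \ref{normal} and Cauchy's estimates, $R$ is bounded and Lipschitz on the ball $|Z|\le K$, uniformly in $t$ and $\e$. So for small $T$ the map
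$$Z\mapsto Z^0+G\,R(\cdot,Z,1/k)$$
is a contraction of the ball $\|Z\|\le K$ into itself, uniformly in $k$. Its fixed point is the required solution. It is holomorphic in $k$ as a uniform limit of iterates, and $\|Z-Z^0\|\le CT$.

For $Z^0$ we have $V=W=U=P=0$. By \eqref{tanh}, its value of $Y_1(T)$ is $\beta_1\tanh(k\varphi)/\omega_1(T)$ plus a term independent of $\beta$. This proves \eqref{delta}. $\Box$

\section{The non-subanalyticity of small spheres}

We use two standard facts \cite{vdD,DM}. First, the compact subanalytic sets are definable in an o-minimal structure $\R_{\rm an}$; in particular the class of definable sets is closed under Boolean operations and projections. Second, a bounded function on $(0,\e_0)$ definable in $\R_{\rm an}$ is given near $0$ by a convergent power series in $\e^{1/N}$ for some integer $N$.

\begin{theor}\label{main}
Let $\gamma$ be the projection of a Goh--Legendre extremal of a real analytic sub-Riemannian structure, with $\gamma(0)=q_0$. Then for every sufficiently small $T>0$ the point $\gamma(T)$ lies on the sphere $S_T$, and $S_T$ is not subanalytic in any neighborhood of this point.
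\end{theor}

{\bf Proof.} The first assertion is contained in Lemma \ref{coerc}. Take $T$ so small that Propositions \ref{apriori} and \ref{holom} apply and that the constant in \eqref{delta} satisfies
\begin{equation}\label{smallT}
CT<\frac1{\omega_+\sinh4\omega_+}.
\end{equation}
By these propositions, for small real $\e$ the problem \eqref{prob} has a unique solution $q_\beta(\e)$. It lies on $S_T$, tends to $\gamma(T)$ as $\e\to0$, and is the endpoint of the solution from Proposition \ref{holom}.

Suppose that $S_T$ is subanalytic near $\gamma(T)$. Then its intersection $S$ with a small closed coordinate ball about $\gamma(T)$ is definable in $\R_{\rm an}$. For small $\e$ the point $q_\beta(\e)$ is the unique minimum point of $f$ on $S\cap\{x\ge T-\e^{3/2}\}$. So it is a definable function of $\e$, and therefore so is the bounded function
$$\Delta(1/\e)=\e^{-2}\Bigl(y_1\bigl(q_{(1,0,\dots,0)}(\e)\bigr)-y_1\bigl(q_0(\e)\bigr)\Bigr),$$
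in which $q_0(\e)$ denotes $q_\beta(\e)$ for $\beta=0$. Consequently $\Delta(k)=F(k^{-1/N})$ for large real $k$, where $F$ is holomorphic near $0$. By the identity theorem this equality holds for all $k$ of large modulus with $\re k>1/T$. Thus $\Delta(k)\to F(0)$ as $|k|\to\infty$ in this half-plane.

On the other hand, consider the points
$$k_j=\frac2T+\frac{\pi ij}{2\varphi},\qquad j=1,2,\dots$$
Put $s=2\varphi/T\le2\omega_+$. Then $\tanh k_j\varphi$ equals $\tanh s$ for even $j$ and $\coth s$ for odd $j$. Since $\coth s-\tanh s=2/\sinh2s$, estimates \eqref{delta} and \eqref{smallT} give
$$|\Delta(k_{j+1})-\Delta(k_j)|\ge\frac{2}{\omega_+\sinh4\omega_+}-2CT>0$$
for all $j$. So $\Delta(k_j)$ has no limit, which is a contradiction. $\Box$

\begin{cor}\label{rank2}
Let $D$ be the distribution of a real analytic sub-Riemannian structure of rank $2$.
\begin{enumerate}
\item If $D^3(q_0)\neq D^2(q_0)$, then no sufficiently small sphere about $q_0$ is subanalytic.
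\item If $M$ is connected and $n\ge4$, this holds for all $q_0$ outside a proper analytic subset of $M$.
\item If $D$ is equiregular, then small spheres are subanalytic if and only if $n\le3$.
\end{enumerate}
\end{cor}

{\bf Proof.} Item (1) follows from Lemma \ref{char} and Theorem \ref{main}.

Let $n\geq 4$. Always $\dim D^2\le3$. The analytic set $\{\dim D^3\le3\}$ has no interior points, since otherwise $D$ or $D^2$ would be integrable on some open set. This gives (2).

For an equiregular distribution with $n\ge4$ this analytic set is empty. For $n\le3$ an equiregular structure of rank $2$ is Riemannian or contact, and \cite{Ag} applies. $\Box$

\section{The spheres that are not o-minimal}

In the previous section the oscillation appeared only for complex $k$. If the linearized equations have exponents that are neither real nor imaginary, it can appear on the sphere itself. Consider the two structures with the orthonormal frames
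\begin{align}
&X_0=\p_x+y\p_w+w^2\p_z,\quad X_1=\p_y&&\text{on }\R^4,\label{ex1}\\
&X_0=\p_x+\tfrac12(4y_1^2+y_2^2)\p_z,\quad X_1=\p_{y_1},\quad X_2=\p_{y_2}+y_1\p_w&&\text{on }\R^5.\label{ex2}
\end{align}
They are homogeneous for the dilations with weights $(1,1,2,5)$ and $(1,1,1,2,3)$ respectively. The Lie algebras that they generate have the bases
$$X_0,X_1,\p_w,w\p_z,y\p_z,\p_z\qquad\text{and}\qquad X_0,X_1,X_2,\p_w,y_1\p_z,y_2\p_z,\p_z.$$
The corresponding Carnot groups are a $6$-dimensional group $G_1$ of rank $2$ and step $5$, and a $7$-dimensional group $G_2$ of rank $3$ and step $3$. We view Carnot groups in exponential coordinates.

\begin{theor}\label{wild}
The spheres about the origin of the structures \eqref{ex1} and \eqref{ex2} are not definable in any o-minimal expansion of the real field. The same is true for the spheres of $G_1$ and $G_2$, of the free Carnot groups of rank $2$ and step at least $5$, and of the free Carnot groups of rank at least $3$ and step at least $3$.
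\end{theor}

{\bf Proof.} In each case the unit ball is obtained from any sphere by dilations, which are polynomial. Each of the groups listed has a polynomial map to $\R^4$ or $\R^5$ that takes the fields of its orthonormal frame to the fields \eqref{ex1} or \eqref{ex2}, or to zero. This map takes the unit ball onto the unit ball.

It is therefore enough to treat the unit balls $B$ of \eqref{ex1} and \eqref{ex2}. Suppose that one of them is definable in an o-minimal structure. Minima, limits and derivatives of definable functions are definable \cite{DM}. Using these operations we shall define an infinite discrete subset of $\R$, which is impossible.

We keep the notation $E=\int_0^1(1-u_0)\,dt$. In both examples $E=1-x(1)$ and $\int|\dot y|^2\le2E$, so $\|y\|^2\le2E$. We also use the function
$$g(s)=\tfrac14(\cosh s\,\sin s-\sinh s\,\cos s),\qquad g'(s)=\tfrac12\sinh s\,\sin s.$$
It satisfies $g''''=-4g$, $g(0)=g'(0)=g''(0)=0$ and $g'''(0)=1$.

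\medskip
{\bf 1)} \emph{The structure \eqref{ex1}.} For $k>0$ let $v(k)$ be the minimum of
$$\tfrac12\int_0^k\bigl((\psi'')^2+4\psi^2\bigr)\,ds$$
subject to $\psi(0)=\psi'(0)=\psi'(k)=0$ and $\psi(k)=1$. We claim that
\begin{equation}\label{lim1}
k^3v(k)=\lim_{\delta\to0+}\delta^{-2}\min\bigl\{1-x+2k^4z\bigr\},
\end{equation}
where the minimum is taken over the points of $B$ with $y=0$, $|w-\delta|\le\delta^2$ and $1-x\le\delta$.

By a change of the time scale, $k^3v(k)$ is the minimum of $\int_0^1(\frac12\ddot\psi^2+2k^4\psi^2)\,dt$ with the same boundary values. Let $\psi_*$ be the minimizer on $[0,1]$. The control $u_1=\delta\ddot\psi_*$, $u_0=(1-u_1^2)^{1/2}$ leads to a point with
$$y=0,\qquad w=\delta+O(\delta^3),\qquad 1-x=O(\delta^2),$$
at which $1-x+2k^4z=\delta^2k^3v(k)+O(\delta^4)$. This gives the upper bound in \eqref{lim1}.

Conversely, take a trajectory ending at any admissible point, and put $\psi(t)=\int_0^ty$. Then $\|w\|^2,\|\psi\|^2\le2E$ and $\|w-\psi\|\le E\sqrt{2E}$. Hence $z(1)\ge\int\psi^2-CE^2$. Since $E\le\delta$,
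$$1-x(1)+2k^4z(1)\ge\int_0^1\Bigl(\tfrac12(1-2Ck^4\delta)\ddot\psi^2+2k^4\psi^2\Bigr)dt.$$
Here $\psi(0)=\dot\psi(0)=\dot\psi(1)=0$ and $\psi(1)=\delta+O(\delta^{3/2})$. This gives the lower bound. So \eqref{lim1} holds, and $v$ is definable.

The minimizer on $[0,k]$ is the unique solution of $\psi''''=-4\psi$ with the given boundary values. It has the form $\psi=a g'+bg$, where
$$a=\psi''(0)=\frac{g'(k)}{g'(k)^2-g(k)g''(k)}.$$
By the Hamilton--Jacobi equation, $-v'(k)$ is the constant value of the Hamiltonian along the minimizer. At $s=0$ this value is $\frac12\psi''(0)^2$. Thus the definable set $\{k>0:v'(k)=0\}$ is $\{\pi,2\pi,3\pi,\dots\}$.

\medskip
{\bf 2)} \emph{The structure \eqref{ex2}.} For $k>0$ and $\eta\in\R^2$ let $v(k,\eta)$ be the minimum of
$$\tfrac12\int_0^k\bigl(|y'|^2+4y_1^2+y_2^2+2\sqrt5\,y_1y_2'\bigr)\,ds,\qquad y(0)=0,\quad y(k)=\eta.$$
The Fourier symbol of this quadratic form is a Hermitian matrix with trace $2\sigma^2+5$ and determinant $(\sigma^2+4)(\sigma^2+1)-5\sigma^2=\sigma^4+4$. So the form is coercive on $H^1_0$. Hence the minimizer exists and is unique, and the minimum depends continuously on the coefficient of $|y'|^2$. We claim that
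\begin{equation}\label{lim2}
k\,v(k,\eta)=\lim_{\delta\to0+}\delta^{-2}\min\bigl\{1-x+k^2z+\sqrt5\,kw\bigr\},
\end{equation}
where the minimum is taken over the points of $B$ with $y=\delta\eta$ and $1-x\le\delta$.

The upper bound is obtained as before, with $\bar u=\delta\dot y_*$, where $y_*$ is the minimizer rescaled to $[0,1]$. For the lower bound note that $w(1)=\int y_1\dot y_2$ and $z(1)\ge\frac12\int(4y_1^2+y_2^2)-4E^2$. Since $E\le\delta$, the function in braces is at least
$$\tfrac12\int_0^1\bigl((1-4k^2\delta)|\dot y|^2+k^2(4y_1^2+y_2^2)+2\sqrt5\,k\,y_1\dot y_2\bigr)\,dt.$$
This proves \eqref{lim2}, so $v$ is definable.

The Euler--Lagrange equations are $y_1''=4y_1+\sqrt5\,y_2'$ and $y_2''=y_2-\sqrt5\,y_1'$. Their solutions with $y(0)=0$ are $y(s)=\Phi(s)y'(0)$, where
$$\Phi=\begin{pmatrix}g''-g&\sqrt5\,g'\\-\sqrt5\,g'&g''-4g\end{pmatrix}.$$
By coercivity $\Phi(k)$ is invertible. The Hamilton--Jacobi equation now gives
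$$\p_kv(k,\eta)=-\tfrac12|y'(0)|^2=-\tfrac12|\Phi(k)^{-1}\eta|^2.$$
So the matrix $\Phi(k)\Phi(k)^{\mathsf T}$ is a definable function of $k$. Its off-diagonal entry is $-3\sqrt5\,g(k)g'(k)$, whose zero set is infinite and discrete. $\Box$

\begin{remark}
The step $3$ in Theorem \ref{wild} cannot be lowered, since the spheres of Carnot groups of step $2$ are subanalytic \cite{AS99}.
\end{remark}

\section{Discussion}

\subsection{Degenerate extremals and large radii}
Theorem \ref{main} requires the form $Q_t$ to be definite. It says nothing about the points of a rank $2$ distribution at which $D^3=D^2$. The origin of \eqref{ex1} is such a point, and there the spheres are far from subanalytic. We do not know whether every nonconstant abnormal minimizer of a rank $2$ distribution destroys subanalyticity.

The smallness of $T$ was used to localize the minimizers and to make the error in \eqref{delta} small. It is natural to ask whether the conclusion persists as long as $\gamma$ is the unique minimizer and has no conjugate points.

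\subsection{O-minimality in the generic case}
In the examples of Theorem \ref{wild} the oscillation comes from the exponents $\pm1\pm i$. The exponents $\pm k\omega_1$ in \eqref{sys} are real for real $k$, so the same argument does not apply to a generic rank $2$ structure. This leaves a question: \emph{are the small spheres of a generic analytic rank $2$ structure definable in some o-minimal expansion of $\R_{\rm an}$?} By Corollary \ref{rank2}, for $n\geq4$ such an expansion would have to be strictly larger than $\R_{\rm an}$.

\end{document}
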